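\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sG}{{\mathcal G}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sZ}{{\mathcal Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\divf}{{\rm div}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Relations among 0-cycles]{An unboundedness theorem for relations
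among 0-cycles and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
We prove that rational equivalence of 0-cycles on a very general complex
hypersurface of dimension at least two is generated by curves of bounded
degree if and only if the hypersurface is Fano. We also show that every
smooth complex projective variety of dimension at least three carries a
smooth divisor for which the relations of the Chow group with modulus are
not generated in bounded degree. As an application, the Chow group of the
double along this divisor has no presentation by finitely many algebraic
families of relations. The obstruction is a height on a stratum of a
degeneration in mixed characteristic.
\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
\subsection{Background}
The Chow group of 0-cycles is defined by relations coming from all curves on
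a variety. A moving lemma says that a smaller class of curves is enough.
Such lemmas are the main tool in the theory of 0-cycles on singular varieties
\cite{LW} and of 0-cycles with modulus \cite{KS}. They underlie the
decomposition theorem of Binda-Krishna \cite{BK} and its extension by
Gupta-Krishna-Rathore \cite{GKR}, which link these two theories.

The curves that these lemmas supply are in good position, but they are cut
out by hypersurfaces of arbitrarily large degrees. It is natural to ask
whether one can stay inside a single bounded family of curves. One certainly
can if $\CH_0(X) = \Z$. But infinite-dimensionality in the sense of Mumford
\cite{Mumford} and Roitman \cite{Roitman} is not by itself an obstruction.
For example, the Suslin homology of a split torus is a sum of Milnor
$K$-groups (see \cite[Lecture~5]{MVW}). It is infinite-dimensional when the
rank is at least two. Yet it is presented by multilinearity and the Steinberg
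relation, which form finitely many algebraic families.

\subsection{Objective}
Our goal is to show that, in general, there is no such presentation for the
Chow group of 0-cycles, with or without modulus. Mumford's theorem says that
the length of 0-cycles cannot be bounded. The theorems below say that the
degree of the curves needed to relate them cannot be bounded either, however
many curves and auxiliary points one uses.

\subsection{Main result}
All cycles have rational coefficients. For a projective variety $X$, let
$\sR(X)$ be the space of 0-cycles rationally equivalent to zero. Let
$\sR_e(X)$ be the subspace spanned by the divisors of all rational functions
on all integral curves of degree at most $e$. A space of 0-cycles is
\emph{algebraically generated} if it is spanned by the members of finitely
many algebraic families (see \S~\ref{sec:families}).

\begin{thm}\label{thm:Main-1}
Let $X \subset \P^N_\C$ be a very general hypersurface of degree $d$, where
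$N \ge 3$. The following are equivalent.
\begin{enumerate}
\item $\sR(X) = \sR_e(X)$ for some $e$.
\item $\sR(X)$ is algebraically generated.
\item $d \le N$.
\end{enumerate}
\end{thm}

The new implication is (1) $\Rightarrow$ (3). It says that for $d > N$ and
every $e$, there is a function $X(\C) \to \Q$ which sums to zero over every
principal divisor on every curve of degree at most $e$, but does not factor
through $\CH_0(X)$.

\begin{remk}\label{remk:explicit}
The proof gives explicit examples. Condition (1) fails for every Fermat
surface of degree at least four. For $d > N \ge 4$ and any transcendental
$\tau$, it fails for the hypersurface
\[
 x_4 \cdots x_N \sum_{i=0}^N x_i^{d-N+3} = \tau \sum_{i=0}^N x_i^d .
\]
Theorem~\ref{thm:Main-2}(1) below also holds for all these hypersurfaces.
\end{remk}

\begin{remk}
These results fall short of a full analogue of the Mumford-Roitman theorem.
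We do not know whether (1) fails for every variety with a nonzero holomorphic
form of degree at least two (see Question~\ref{ques:forms}).
\end{remk}

\subsection{Application I: Chow groups with modulus and doubles}
Let $D \subset X$ be an effective Cartier divisor. Let $\sR(X|D)$ and
$\sR(X,D)$ be the spaces of relations defining $\CH_0(X|D)$ and the Suslin
homology of $X \setminus D$, respectively. Then
$\sR(X|\mu D) \subset \sR(X,D)$ for all $\mu \ge 1$. We show that relations
of an arbitrarily large modulus do not follow from relations of bounded
degree, even if the latter satisfy only Suslin's weaker boundary condition.

\begin{thm}\label{thm:Main-2}
Let $N \ge 3$.
\begin{enumerate}
\item
If $D \subset \P^N_\C$ is a very general hypersurface of degree $d > N$, then
\[
 \sR(\P^N|\mu D) \not\subset \sR_e(\P^N,D) \quad
 \text{for all } \mu, e \ge 1.
\]
\item
Every smooth complex projective variety $X$ of dimension $N$ contains a
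smooth ample divisor $D$ such that $\sR(X|\mu D) \not\subset \sR_e(X,D)$ for
all $\mu, e \ge 1$.
\end{enumerate}
\end{thm}

Hence the moving lemma \cite[Corollary~1.3]{GKR} admits no version with a
degree bound, already on $\P^3$. The decomposition theorem carries this over
to singular varieties.

\begin{cor}\label{cor:double}
Let $(X,D)$ be one of the pairs in Theorem~\ref{thm:Main-2}, and let
$S_X = X \amalg_D X$ be the double. The space of relations defining the lci
Chow group $\CH_0(S_X)$ is not algebraically generated.
\end{cor}

\subsection{Application II: other varieties and 1-cycles}
The ambient projective space in Theorem~\ref{thm:Main-1} can be replaced by
any smooth projective variety.

\begin{cor}\label{cor:ambient}
Let $Y$ be a smooth complex projective variety of dimension $N \ge 3$, and
let $H$ be an ample and globally generated line bundle on $Y$. If $d > N$ and
$X \in |dH|$ is very general, then $\sR(X) \ne \sR_e(X)$ for all $e$.
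\end{cor}

The first step of the proof also gives a general constraint.

\begin{prop}\label{prop:one-cycles}
Let $X$ be a complex projective variety with $\sR(X) = \sR_e(X)$. Then
$\CH_1(X)_\Q$ is spanned by curves of degree at most $e$. In particular,
1-cycles modulo algebraic equivalence form a finite-dimensional $\Q$-vector
space.
\end{prop}

For the quintic threefold, this gives a second proof of
Theorem~\ref{thm:Main-1}, by the theorem of Clemens \cite{Clemens} on its
Griffiths group.

\subsection{Overview of proofs}
In \S~\ref{sec:Rel}, we regard a point of a variety $S$ over $\ov{k(s)}$ as a
curve on $S$ over $k$. This defines a height with values in the quotient of
$\CH_1(S)_\Q$ by the curves of degree at most $e$. The height kills $\sR_e$,
and it kills all of $\sR$ only if this quotient is zero. The argument is
close to the way in which Koll\'ar \cite[IV.3.13]{Kollar} and Tian-Zong
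\cite[\S~3]{TZ} pass from 0-cycles to 1-cycles on rationally connected
varieties.

The quotient is nonzero on a supersingular Fermat surface in large
characteristic. Jumps of the Picard number have long been used to study the
boundary map on $K_1$ of surfaces, for instance by Mildenhall
\cite{Mildenhall} and Asakura-Saito \cite{AS}.

A smooth hypersurface of higher dimension has Picard number one in every
characteristic. We therefore degenerate it to a reducible hypersurface having
the Fermat surface as a stratum. We weight the height of the reduction of a
point by a determinant formed from its distances to the components. In
\S~\ref{sec:Res}, we control this weight by a reciprocity law. The law is a
form of the familiar vanishing of double residues in Milnor $K$-theory (see
\cite[\S~3]{Rost}), and we prove the version we need. We construct the
resulting homomorphism in \S~\ref{sec:psi} and deduce the main results in
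\S~\ref{sec:Proofs}.

\subsection{Notations}
We write $\sZ_0(U)$ for the $\Q$-vector space on the closed points of $U$. We
write $(a)$ for the divisor of a form $a$. Degrees refer to a fixed ample
line bundle. A member of a linear system on a complex variety is \emph{very
general} if it has an equation whose coefficients are algebraically
independent over a fixed countable field of definition of the system.

We often use Steinitz's theorem in the following form. Let $L$ be an
algebraically closed field of characteristic zero and of cardinality
$2^{\aleph_0}$. Then every embedding of a countable subfield of $\C$ into $L$
extends to an isomorphism $\C \cong L$. Such an isomorphism preserves all the
spaces of relations that we consider.

\section{Relations of bounded degree}\label{sec:Rel}
\subsection{Review of the relations}
Let $X$ be a reduced projective scheme over an algebraically closed field.
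Let $D \subset X$ be an effective Cartier divisor, possibly empty. Consider
an integral curve $\Gamma \not\subset D$ with normalization
$\gamma \colon \Gamma_n \to X$, and a nonzero rational function $f$ on it. We
write $\divf(f)$ for the push-forward of its divisor to $X$.

The space $\sR(X,D) \subset \sZ_0(X \setminus D)$ is spanned by those
$\divf(f)$ for which $f = 1$ at every point of $\gamma^{-1}(D)$. The subspace
$\sR(X|D)$ is spanned by those for which $f \equiv 1$ modulo $\gamma^*(D)$. A
subscript $e$ means that only curves of degree at most $e$ are allowed. We
drop $D$ if it is empty.

Both conditions on $f$ are preserved by pull-backs and norms along finite
maps of smooth curves. So if $\pi \colon X' \to X$ is finite and surjective,
$D' = \pi^*(D)$, and $X'$ has the induced polarization, then
\begin{equation}\label{eqn:finite}
 \pi_* \sR_e(X',D') \subset \sR_e(X,D), \qquad
 \pi_* \sR(X'|D') = \sR(X|D).
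\end{equation}

\subsection{Algebraic families}\label{sec:families}
An \emph{algebraic family} of 0-cycles on $U$ is a family
$z_t = \sum_i n_i[\alpha_i(t)]$, where $t$ runs through a variety $T$, the
$\alpha_i \colon T \to U$ are finitely many morphisms, and $n_i \in \Q$.

\begin{lem}\label{lem:family}
Over $\C$, an algebraic family whose members all lie in $\sR(X,D)$ is
contained in $\sR_e(X,D)$ for some $e$.
\end{lem}
\begin{proof}
By Noetherian induction, it suffices to find a bound over a dense open subset
of an irreducible $T$. The data are defined over a countable algebraically
closed field $k_0$. Choose $t \in T(\C)$ generic over $k_0$ and write
$z_t = \sum_j m_j \divf(f_j)$ as in the definition of $\sR(X,D)$. The
normalized curves, the functions, and their zeros and poles are defined over
a finitely generated extension of $k_0(T)$. They spread out over a variety
$T'$ dominating $T$. After shrinking $T'$, the degrees are constant, and the
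identity and the boundary conditions hold in every fibre. The image of $T'$
contains a dense open subset of $T$.
\end{proof}

\subsection{A height}
Let $S$ be a projective variety over an algebraically closed field $k$. Let
$Q_e(S)$ be the quotient of $\CH_1(S)_\Q$ by the span of the curves of degree
at most $e$. Put $K = \ov{k(s)}$. A point $x \in S(K)$ comes from a morphism
$\xi \colon T \to S$, where $T$ is a smooth projective curve with
$k(s) \subset k(T) \subset K$. The class
\[
 h(x) = \frac{\xi_*[T]}{[k(T):k(s)]} \in Q_e(S)
\]
does not depend on $T$. We extend it linearly to
$h \colon \sZ_0(S_K) \to Q_e(S)$.

\begin{lem}\label{lem:height}
The map $h$ has the following properties.
\begin{enumerate}
\item It vanishes on $\sR_e(S_K)$.
\item It vanishes on $B(K)$ for every curve $B \subset S$ over $k$ of degree
at most $e$.
\item If $C \subset S$ is an integral curve and $\varphi \in k(C)$ is
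nonconstant, then $h(\divf(1+s\varphi)) = [C]$.
\item Suppose that $S \subset \P^3_k$ is a surface of degree at most $e$.
Then $h(\Gamma \cdot S_K) = 0$ for every integral curve
$\Gamma \subset \P^3_K$ of degree at most $e$ not contained in $S_K$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $f$ be a function on an integral curve $\Gamma \subset S_K$ of
degree at most $e$. Choose $T$ so that $\Gamma$, $f$, and the zeros and poles
of $f$ are defined over $k(T)$. The closure $\sG \subset S \times T$ of
$\Gamma$ is flat over $T$. So the components of its fibres have degree at
most $e$. The divisor of $f$ on $\sG$ is the closure of $\divf(f)$ plus a
combination of such components. Its push-forward is zero in $\CH_1(S)$. This
proves (1).

Part (2) is clear. In (3), the poles of $1+s\varphi$ are $k$-points and have
height zero. There are $\deg(\varphi)$ zeros, counted with multiplicity. Each
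is defined over a copy of $k(C)$ in which $s = -1/\varphi$, so it has height
$[C]/\deg(\varphi)$.

For (4), form the closure $\sG \subset \P^3 \times T$ in the same way. The
cycle $\sG \cdot (S \times T)$ is the closure of $\Gamma \cdot S_K$ plus
vertical curves of degree at most $e$. By the projection formula
\cite[Proposition~2.3]{Fulton}, its push-forward to $\CH_1(S)$ is the
restriction of a class in $\CH_2(\P^3)$. It is thus a multiple of a plane
section, which is zero in $Q_e(S)$.
\end{proof}

\section{Residues of 0-cycles}\label{sec:Res}
In this section, $L$ is an algebraically closed field, complete for a
nontrivial valuation $v \colon L^\times \to \R$. Its valuation ring is $V$
and its residue field is $K$. A bar denotes reduction of forms over $V$, and
of points and 0-cycles on $\P^N_L$. Tensor products and exterior powers are
taken over $\Q$.

Recall that if $\sX$ is smooth and projective of relative dimension $n$ over
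$V$, and $n$ forms cut out a finite subscheme of the special fibre, then
their zero scheme in $\sX$ is finite and flat over $V$. Hence their
intersection cycle commutes with reduction.

\subsection{A reciprocity law}
Let $\Gamma \subset \P^N_L$ be an integral curve with normalization
$\gamma \colon \Gamma_n \to \P^N_L$. Let $g_0, \ldots, g_r$ be nonzero
rational functions on it. Let $\Sigma \subset \Gamma_n(L)$ be the set of all
their zeros and poles.

By the semistable reduction theorem (see \cite{BL}, \cite{Temkin}),
$\Gamma_n$ has a semistable model over $V$ to which $\gamma$ extends, whose
special fibre has smooth components, and on which the points of $\Sigma$
reduce to distinct smooth points. For each component $C$ of the special
fibre, $\gamma(C)$ is a point or a curve of degree at most $\deg(\Gamma)$.

Let $v_C$ be the valuation of $L(\Gamma)$ defined by $C$. For $g$ one of the
$g_i$, let $\wt{g}_C \in K(C)^\times$ be the reduction of $g/c$, where
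$c \in L^\times$ and $v(c) = v_C(g)$. It is well defined up to $K^\times$.
The formal fibres of the model are open discs and annuli. The description of
the units on these gives the following facts (see \cite[\S~5]{BPR}).
\begin{enumerate}
\item[(a)]
If $x \in \Sigma$ reduces to $y \in C$, then $\ord_y(\wt{g}_C) = \ord_x(g)$.
If this order is zero, then $v(g(x)) = v_C(g)$. At all other smooth points of
the special fibre lying on $C$, the function $\wt{g}_C$ is a unit.
\item[(b)]
If $y \in C \cap C'$ is a node and $n = \ord_y(\wt{g}_C)$, then
$\ord_y(\wt{g}_{C'}) = -n$ and $v_{C'}(g) = v_C(g) + n\ell$. Here $\ell$ is
the thickness of the node, which does not depend on $g$.
\end{enumerate}
We put
\[
 \omega_{C,i} = (-1)^i \bigwedge_{j \ne i} v_C(g_j) \in
 {\textstyle\bigwedge^r} \R, \qquad
 \rho_x = \sum_{i=0}^r \ord_x(g_i)\, \omega_{C,i},
\]
where in the second formula $x \in \Sigma$ reduces to a point of $C$.

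\begin{lem}\label{lem:reciprocity}
In $\sZ_0(\P^N_K) \otimes \bigwedge^r \R$, one has
\begin{equation}\label{eqn:rec}
 \sum_{x \in \Sigma} [\ov{\gamma(x)}] \otimes \rho_x =
 \sum_C \sum_{i=0}^r \gamma_* \divf(\wt{g}_{i,C}) \otimes \omega_{C,i}.
\end{equation}
\end{lem}
\begin{proof}
By (a), the smooth points of the special fibre contribute the left side to
the right side. We show that the two branches at a node $y \in C \cap C'$
cancel. Put $a_i = v_C(g_i)$ and $n_i = \ord_y(\wt{g}_{i,C})$. The branch $C$
contributes $\rho = \sum_i n_i \omega_{C,i}$. If $\eta$ is an extra basis
vector, then $\rho$ is characterized by the identity
\[
 \bigwedge_{i=0}^r (a_i + n_i\eta) \equiv \eta \wedge \rho
 \mod {\textstyle\bigwedge^{r+1}} \R
\]
in $\bigwedge^{r+1}(\R \oplus \Q\eta)$. Apply the automorphism which fixes
$\R$ and sends $\eta$ to $\eta + \ell$. We see that $\rho$ is unchanged when
each $a_i$ is replaced by $a_i + n_i \ell$. By (b), the branch $C'$ therefore
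contributes $-\rho$.
\end{proof}

\subsection{The residue homomorphism}
Let $U_1, \ldots, U_r$ be forms over $V$ in $x_0, \ldots, x_N$, and put
$u_j = U_j/x_0^{\deg U_j}$. Let $W \subset \P^N_K$ be the common zero locus
of all $\ov{U}_j$. Let $W_i$ be the common zero locus of the $\ov{U}_j$ with
$j \ne i$.

Let $\theta \colon \sZ_0(\P^N_K) \to A$ be a linear map which vanishes on all
points outside $W \cap \{x_0 \ne 0\}$. For $x \in \P^N(L)$, we set
\begin{equation}\label{eqn:Theta}
 \Theta(x) = \theta(\ov{x}) \otimes v(u_1(x)) \wedge \cdots \wedge v(u_r(x))
\end{equation}
if $x_0U_1 \cdots U_r$ does not vanish at $x$, and $\Theta(x) = 0$ otherwise.
This defines a linear map
$\Theta \colon \sZ_0(\P^N_L) \to A \otimes \bigwedge^r \R$.

\begin{prop}\label{prop:residue}
Assume the following.
\begin{enumerate}
\item $\theta$ vanishes on $\sR_e(W)$.
\item $\theta(C \cdot (\ov{U}_i)) = 0$ for every $i$ and every integral curve
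$C \subset W_i$ of degree at most $e$ not contained in $W$.
\end{enumerate}
Let $f$ be a nonzero rational function on an integral curve
$\Gamma \subset \P^N_L$ of degree at most $e$. Suppose that $f(x) = 1$ for
every $x \in \Gamma_n$ such that $U_1 \cdots U_r$ vanishes at $\gamma(x)$ and
$\theta(\ov{\gamma(x)}) \ne 0$. Then $\Theta(\divf(f)) = 0$.
\end{prop}
\begin{proof}
There is nothing to prove if $x_0U_1 \cdots U_r$ vanishes on $\Gamma$.
Otherwise, we apply $\theta \otimes 1$ to \eqref{eqn:rec} with
$(g_0, \ldots, g_r) = (f, u_1, \ldots, u_r)$.

Let $x \in \Sigma$ have $\theta(\ov{\gamma(x)}) \ne 0$. Then all $u_j$ are
regular at $x$. If none vanishes there, (a) gives
$\rho_x = \ord_x(f) \bigwedge_j v(u_j(x))$. If one vanishes, then $f(x) = 1$.
In that case $\ord_x(f) = 0$ and $v_C(f) = 0$ for the component $C$ to which
$x$ reduces, so $\rho_x = 0$. The left side is thus $\Theta(\divf(f))$.

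We claim that each term on the right side is zero. This is clear if
$\gamma(C)$ is a point or lies in $\{x_0 = 0\}$. If $\gamma(C)$ is a curve in
$W$, it follows from (1), since $\gamma_*\divf(\wt{g}_{i,C})$ is the divisor
of a norm.

In the remaining case, some $\ov{U}_i$ does not vanish on $\gamma(C)$, and
$v_C(u_i) = 0$. Hence $\omega_{C,j} = 0$ for all $j \ne i$. For the same
reason, $\omega_{C,i} = 0$ unless $\gamma(C) \subset W_i$. If
$\gamma(C) \subset W_i$, then $\gamma_*\divf(\wt{u}_{i,C})$ is a multiple of
$\gamma(C) \cdot (\ov{U}_i)$ plus a cycle on $\{x_0 = 0\}$. It is killed by
$\theta$ because of (2).
\end{proof}

\subsection{Specialization}
\begin{lem}\label{lem:sp}
Let $\sX \subset \P^N_V$ be closed and smooth over $V$, with connected
fibres. If $\sR(\sX_L) = \sR_e(\sX_L)$, then $\sR(\sX_K) = \sR_e(\sX_K)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:reciprocity} with $r = 0$, reduction maps $\sR_e(\sX_L)$
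into $\sR_e(\sX_K)$. It remains to lift $\divf(f)$ to $\sR(\sX_L)$ for a
function $f$ on an integral curve $C \subset \sX_K$. Put $n = \dim(\sX_K)$.
Choose forms $q_1, \ldots, q_{n-1}$ cutting out a curve on $\sX_K$ which
contains $C$. Choose forms $a, b$ of the same degree, vanishing on no
component of this curve, such that $a/b$ equals $f$ on $C$ and $1$ on the
other components. Then $(q_1) \cdots (q_{n-1}) \cdot ((a) - (b))$ is a
positive multiple of $\divf(f)$. We now lift all the forms to $V$.
\end{proof}

\section{The homomorphism $\psi$}\label{sec:psi}
We fix $d > N \ge 3$. We put $\delta = d - N + 3 \ge 4$ and
\[
 G = x_0^\delta + \cdots + x_N^\delta, \qquad
 G_0 = x_0^\delta + x_1^\delta + x_2^\delta + x_3^\delta .
\]
We identify $\P^3$ with $\{x_4 = \cdots = x_N = 0\}$. We also fix a form
$F_0 \in \Z[x_0, \ldots, x_N]$ of degree $d$ which does not vanish
identically on the Fermat curve $\{x_0 = G_0 = 0\} \subset \P^3_\Q$.

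In this section, $X \subset \P^N_\C$ is a smooth hypersurface of degree $d$
of one of two types.
\begin{enumerate}
\item[(I)] $X$ is very general. Here we take $F_0 = x_1^d$.
\item[(II)] $X$ is given by $G x_4 \cdots x_N = \tau F_0$, with $\tau$
transcendental.
\end{enumerate}
The examples of Remark~\ref{remk:explicit} are of type (II). For the Fermat
surface, take $N = 3$ and $F_0 = x_1^d$, and rescale $x_1$. We fix an integer
$e \ge \delta(d+1)$.

\subsection{The Fermat surface}
\begin{lem}\label{lem:Fermat}
For all large primes $p \equiv -1 \pmod{\delta}$, the surface
$S = \{G_0 = 0\} \subset \P^3$ over $\ov{\F}_p$ has $Q_e(S) \ne 0$.
\end{lem}
\begin{proof}
Integral curves of degree at most $e$ in $\P^3$ have finitely many possible
Hilbert polynomials, independently of the characteristic. The corresponding
Hilbert scheme of the Fermat surface is of finite type over $\Z$. So it is
flat over $\Z_p$ for large $p$. Its $\ov{\F}_p$-points then lift to the rings
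of integers of finite extensions of $\Q_p$. It follows that the classes of
the curves of degree at most $e$ on $S$ lie in the image of the
specialization map on N\'eron-Severi groups.

In characteristic zero, the Picard number is at most $b_2 - 2p_g$, and
$p_g > 0$ since $\delta \ge 4$. On the other hand, $\NS(S)$ has rank $b_2$
when $p \equiv -1 \pmod{\delta}$, by a theorem of Tate (see \cite{Tate},
\cite{SK}). So these curves do not span $\NS(S)_\Q$.
\end{proof}

We fix such a prime $p$, so large that $F_0$ does not vanish identically on
$S \cap \{x_0 = 0\}$. We put $k = \ov{\F}_p$ and $K = \ov{k(s)}$. We extend
the height $h \colon \sZ_0(S_K) \to Q_e(S)$ by zero to $\sZ_0(\P^N_K)$. The
curve $S \cap \{x_0F_0 = 0\}$ has degree at most $e$. So
Lemma~\ref{lem:height}(2) gives
\begin{equation}\label{eqn:support}
 h(y) = 0 \quad \text{if } x_0F_0 \text{ vanishes at } y \in \P^N(K).
\end{equation}

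\subsection{The degeneration}
Choose positive real numbers $\beta_3, \ldots, \beta_N$ such that
$1, \beta_3, \ldots, \beta_N$ are linearly independent over $\Q$. Give the
rational function field $\Q_p(s, c_3, \ldots, c_N)$ the Gauss valuation with
\[
 v(p) = 1, \qquad v(s) = 0, \qquad v(c_j) = \beta_j .
\]
Its residue field is $\F_p(s)$. Extend $v$ to an algebraic closure and let
$L$ be the completion. Then $L$ is algebraically closed of cardinality
$2^{\aleph_0}$, and its residue field is $K$. Put $t = c_3 \cdots c_N$.

In case (II), we let $F = F_0$. In case (I), we choose a form
$F \equiv F_0 \pmod p$ of degree $d$ over $\Z_p$ whose coefficients are
algebraically independent over $\Q$. We set
\[
 E = G x_4 \cdots x_N - tF .
\]
Since $t$ is transcendental over $\Q_p$, there is in both cases an
isomorphism $\C \cong L$ which carries $X$ to $X_L = \{E = 0\}$.

We now apply \eqref{eqn:Theta} to $\theta = h$ and the $N-2$ forms
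$G, x_4, \ldots, x_N$. Here $W = S_K$. Restricting $\Theta$ to $X_L$, we get
\[
 \psi \colon \sZ_0(X_L) \to Q_e(S) \otimes {\textstyle\bigwedge^{N-2}} \R .
\]
Note that $\psi$ vanishes on all points with $x_0 = 0$.

\begin{prop}\label{prop:vanishing}
The map $\psi$ vanishes on $\sR_e(X_L)$.
\end{prop}
\begin{proof}
We check the hypotheses of Proposition~\ref{prop:residue}. Hypothesis (1) is
Lemma~\ref{lem:height}(1). If we omit $G$, the remaining forms cut out
$\P^3$, and hypothesis (2) is Lemma~\ref{lem:height}(4).

If we omit $x_j$ for some $j \ge 4$, the remaining forms cut out the
threefold $\{G_0 + x_j^\delta = 0\} \subset \P^4$. Its projection $\pi$ to
$\P^3$ is finite, pulls $\sO(1)$ back to $\sO(1)$, and is the identity on
$S$. We have $\pi^*(S) = \delta\,(x_j)$. Hence
$\delta\, C \cdot (x_j) = \pi_*(C) \cdot S_K$ for every curve $C$ as in
hypothesis (2). So Lemma~\ref{lem:height}(4) applies again.

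Finally, suppose that $G x_4 \cdots x_N$ vanishes at $x \in X_L$. Then
$F(x) = 0$, and $h(\ov{x}) = 0$ by \eqref{eqn:support}. The condition on $f$
in Proposition~\ref{prop:residue} is therefore empty.
\end{proof}

\subsection{A relation detected by $\psi$}
Let $P \subset \P^N_V$ be the linear subspace given by $x_j = c_jx_0$ for
$4 \le j \le N$. It has coordinates $x_0, \ldots, x_3$, and its special fibre
is $\P^3_K$.

\begin{prop}\label{prop:test}
For every $M \ge 1$, there are forms $q, a, b$ on $P$, with
$\deg(a) = \deg(b)$ and $a$ divisible by $x_0^M$, such that the following
hold on $P_L$.
\begin{enumerate}
\item The forms $E, q, b, x_0$ have no common zero.
\item Each of the triples $(E,q,b)$ and $(E,q,b+a)$ has finitely many common
zeros.
\item The cycle $z = (E) \cdot (q) \cdot \big((b+a) - (b)\big)$ lies in
$\sR(X_L)$, and $\psi(z) \ne 0$.
\end{enumerate}
\end{prop}
\begin{proof}
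We have $E|_P = c_4 \cdots c_N E_1$, where
\begin{equation}\label{eqn:E1}
 E_1 = x_0^{N-3}\, G|_P - c_3\, F|_P, \qquad \ov{E}_1 = x_0^{N-3} G_0 .
\end{equation}
By Lemma~\ref{lem:Fermat}, there is an integral curve $C \subset S$ whose
class in $Q_e(S)$ is nonzero. In particular, $C \not\subset \{x_0 = 0\}$. By
our choice of $F_0$ and $p$, the set
$\Pi = \{x_0 = G_0F_0 = 0\} \subset \P^3_k$ is a curve. We choose forms on
$\P^3_k$ as follows.
\begin{itemize}
\item The form $q_0$ vanishes on $C$ but on no component of $\Pi$. Thus
$B = \{x_0G_0 = q_0 = 0\}$ is a curve having $C$ as a component.
\item The form $a_0$ vanishes on every component of $B$ other than $C$, but
not on $C$.
\item The form $b_0$ has degree $M + \deg(a_0)$ and has no zero on the finite
set $\Pi \cap \{q_0 = 0\}$.
\end{itemize}
Every component of $B$ meets $\{x_0 = G_0 = 0\}$, so $b_0$ vanishes on none
of them. Lift $q_0, a_0, b_0$ to forms $q, a_1, b$ over $V$, and put
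$a = s x_0^M a_1$.

A zero of $E$ and $x_0$ on $P_L$ reduces to a point of $\Pi$ by
\eqref{eqn:E1}. This gives (1). Since $s$ is transcendental over $k$, the
form $b_0 + s x_0^Ma_0$ vanishes on no component of $B_K$. So the reductions
of $(E_1,q,b)$ and $(E_1,q,b+a)$ have finitely many common zeros. This gives
(2), and shows that the formation of $z$ commutes with reduction when $E$ is
replaced by $E_1$.

The cycle $z$ is the sum of the divisors of $1 + a/b$ on the components of
$(E) \cdot (q)$, counted with multiplicity. So $z \in \sR(X_L)$. Likewise,
$\ov{z}$ is a sum of divisors of $1 + s\varphi$ on components of $B_K$, where
$\varphi = x_0^Ma_0/b_0$. This function is $1$ on all components except $C$.
Hence
\[
 \ov{z} = m\, \divf\big((1 + s\varphi)|_C\big) \quad
 \text{for some } m \ge 1 .
\]
The function $\varphi|_C$ is nonzero and vanishes on $C \cap \{x_0 = 0\}$, so
it is nonconstant. Lemma~\ref{lem:height}(3) gives $h(\ov{z}) = m[C]$.

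Let $x \in X_L \cap P_L$ have $h(\ov{x}) \ne 0$. Then $x_0F_0$ does not
vanish at $\ov{x}$, by \eqref{eqn:support}. So \eqref{eqn:E1} shows that
$G/x_0^\delta$ has valuation $\beta_3$ at $x$. Also, $x_j/x_0 = c_j$ has
valuation $\beta_j$ for $j \ge 4$. We conclude that
\[
 \psi(z) = h(\ov{z}) \otimes \beta_3 \wedge \cdots \wedge \beta_N
 = m[C] \otimes \beta_3 \wedge \cdots \wedge \beta_N \ne 0 . \qedhere
\]
\end{proof}

\section{The main theorem and applications}\label{sec:Proofs}
\subsection{Proof of Theorem~\ref{thm:Main-1}}
If $d \le N$, then any two points of $X$ are rationally equivalent, by
Roitman \cite{Roitman}. So $\sR(X)$ is spanned by the family $[x] - [y]$.
This proves (3) $\Rightarrow$ (2). Lemma~\ref{lem:family} gives (2)
$\Rightarrow$ (1). If $d > N$, then Propositions~\ref{prop:vanishing}
and~\ref{prop:test} show that $\sR(X) \ne \sR_e(X)$ for all large $e$, hence
for all $e$. This last argument applies to both types (I) and (II).
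\hfill$\square$

\subsection{Proof of Theorem~\ref{thm:Main-2}}
We prove (1) for a hypersurface $D$ of either type. Fix $\mu$ and $e$.

Choose a line $l \subset \{x_0 = 0\}$ not contained in $D$. As $C$ runs
through the integral curves of degree at most $e$ in $\P^N$ not contained in
$D$, the cycles
\[
 C \cdot D - \deg(C)\, (l \cdot D)
\]
form finitely many algebraic families. They lie in $\sR(D)$, because $C$ is
rationally equivalent to $\deg(C)\, l$. By Lemma~\ref{lem:family}, they all
lie in $\sR_{e'}(D)$ for some $e' \ge \max\{e, \delta(d+1)\}$.

We apply \S~\ref{sec:psi} to $D$ and $e'$. We get a field $L$, an equation
$E$ of $D_L$, and a map $\psi$. We extend $\psi$ by zero from $D_L$ to
$\P^N_L$. It kills $\sR_{e'}(D_L)$ and all points with $x_0 = 0$. So it also
kills $C \cdot D_L$ for all curves $C$ as above.

Let $L' = L((\epsilon^\Q))$ be the field of Hahn series, with the valuation
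$v'$ which is trivial on $L$ and has $v'(\epsilon) = 1$. It is complete and
algebraically closed of cardinality $2^{\aleph_0}$, with residue field $L$.
There is an isomorphism $\C \cong L'$ which carries $D$ to $D_{L'}$, so we
may work over $L'$.

We apply \eqref{eqn:Theta} over $L'$ with $r = 1$, $U_1 = E$ and
$\theta = \psi$. We have just verified hypotheses (1) and (2) of
Proposition~\ref{prop:residue}. The condition on $f$ there holds whenever
$f = 1$ over $D_{L'}$. So the resulting map $\Theta$ vanishes on
$\sR_e(\P^N_{L'}, D_{L'})$.

Take $q, a, b$ and $z$ from Proposition~\ref{prop:test} with $M = \mu d$. On
$P_{L'}$, consider
\[
 z' = (E - \epsilon x_0^d) \cdot (q) \cdot \big((b+a) - (b)\big).
\]
By part (2) of that proposition, this is a 0-cycle which reduces to $z$. It
is the sum of the divisors of $f = 1 + a/b$ on the components $\Gamma$ of
$(E - \epsilon x_0^d) \cdot (q)$, counted with multiplicity.

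On such a curve, $D_{L'}$ is cut out by $x_0^d$. By part (1) of the
proposition, $b$ has no zero on $\Gamma \cap D_{L'}$. In particular,
$\Gamma \not\subset D_{L'}$. Since $x_0^{\mu d}$ divides $a$, the function
$f$ has modulus $\mu D_{L'}$. Hence $z' \in \sR(\P^N_{L'}|\mu D_{L'})$.

Finally, $E/x_0^d = \epsilon$ at every point of $z'$. So
$\Theta(z') = \psi(z) \otimes 1 \ne 0$. This proves (1).

For (2), choose a finite surjection $\pi \colon X \to \P^N$. Let
$D_0 \subset \P^N$ be a very general hypersurface of degree $N+1$ such that
$D = \pi^*(D_0)$ is smooth. It exists by Bertini's theorem. If
$\sR(X|\mu D) \subset \sR_e(X,D)$, then \eqref{eqn:finite} gives
$\sR(\P^N|\mu D_0) \subset \sR_e(\P^N,D_0)$. This contradicts (1).
\hfill$\square$

\subsection{Proof of Corollary~\ref{cor:double}}
The regular locus of $S_X$ consists of two copies of $X \setminus D$. Let
$\tau^*_X = \iota_+^* - \iota_-^*$ be the difference of the two projections
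on 0-cycles. By the decomposition theorem (see \cite{BK} and
\cite[\S~4.4]{GKR}), it induces a map $\CH_0(S_X) \to \CH_0(X|D)$, and the
inclusion of the first copy induces a section of this map. So $\tau^*_X$ maps
the relations of $\CH_0(S_X)$ onto $\sR(X|D)$.

The map $\tau^*_X$ takes algebraic families to algebraic families. If the
corollary were false, $\sR(X|D)$ would thus be algebraically generated. It
would lie in some $\sR_e(X,D)$ by Lemma~\ref{lem:family}, contrary to
Theorem~\ref{thm:Main-2}.
\hfill$\square$

\subsection{Proof of Corollary~\ref{cor:ambient}}
Choose a finite map $\pi \colon Y \to \P^N$ with $\pi^*\sO(1) = H$. Choose a
very general hypersurface of degree $d$ whose inverse image
$X_0 = \{\sigma_0 = 0\}$ is smooth. By Theorem~\ref{thm:Main-1} and
\eqref{eqn:finite}, we have $\sR(X_0) \ne \sR_e(X_0)$ for all $e$.

Let $k_0$ be the chosen countable field of definition of $(Y,H)$. Take a
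section $\sigma$ of $dH$ whose coefficients are algebraically independent
over the field generated by $k_0$ and the coefficients of $\sigma_0$. The
equation $\sigma_0 + \epsilon\sigma = 0$ defines a smooth projective scheme
$\sX$ over the valuation ring of $L = \C((\epsilon^\Q))$, with special fibre
$X_0$. Some $k_0$-isomorphism $\C \cong L$ carries $X$ to $\sX_L$. We
conclude by Lemma~\ref{lem:sp}.
\hfill$\square$

\subsection{Proof of Proposition~\ref{prop:one-cycles}}
The field $K = \ov{\C(s)}$ is isomorphic to $\C$ over a countable field of
definition of $X$ and its polarization. So $\sR(X_K) = \sR_e(X_K)$. By parts
(1) and (3) of Lemma~\ref{lem:height}, the class of every integral curve is
zero in $Q_e(X)$. The last assertion follows because the Chow variety of
curves of degree at most $e$ has finitely many components.
\hfill$\square$

\vskip .3cm

The general case remains open.

\begin{ques}\label{ques:forms}
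Let $X$ be a smooth complex projective variety. Is $\sR(X) = \sR_e(X)$ for
some $e$ if and only if $H^0(X, \Omega^i_X) = 0$ for all $i \ge 2$?
\end{ques}

Theorem~\ref{thm:Main-1} answers this for very general hypersurfaces. Our
obstruction needs new curve classes on some specialization of $X$, or on a
stratum of one. It gives nothing for a surface over $\Q$ whose Picard number
jumps at only finitely many primes.

\begin{thebibliography}{99}

\bibitem{AS} M. Asakura, S. Saito, \emph{Surfaces over a $p$-adic field with
infinite torsion in the Chow group of 0-cycles}, Algebra Number Theory
\textbf{1} (2007), 163--181.

\bibitem{BPR} M. Baker, S. Payne, J. Rabinoff, \emph{On the structure of
non-Archimedean analytic curves}, Contemp. Math. \textbf{605} (2013),
93--121.

\bibitem{BK} F. Binda, A. Krishna, \emph{Zero cycles with modulus and zero
cycles on singular varieties}, Compos. Math. \textbf{154} (2018), 120--187.

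\bibitem{BL} S. Bosch, W. L\"utkebohmert, \emph{Stable reduction and
uniformization of abelian varieties I}, Math. Ann. \textbf{270} (1985),
349--379.

\bibitem{Clemens} H. Clemens, \emph{Homological equivalence, modulo algebraic
equivalence, is not finitely generated}, Publ. Math. IH\'ES \textbf{58}
(1983), 19--38.

\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, second edition,
Springer, 1998.

\bibitem{GKR} R. Gupta, A. Krishna, J. Rathore, \emph{A decomposition theorem
for 0-cycles and applications}, arXiv preprint, September 2021.

\bibitem{KS} M. Kerz, S. Saito, \emph{Chow group of 0-cycles with modulus and
higher-dimensional class field theory}, Duke Math. J. \textbf{165} (2016),
2811--2897.

\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties},
Springer, 1996.

\bibitem{LW} M. Levine, C. Weibel, \emph{Zero cycles and complete
intersections on singular varieties}, J. Reine Angew. Math. \textbf{359}
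(1985), 106--120.

\bibitem{MVW} C. Mazza, V. Voevodsky, C. Weibel, \emph{Lecture notes on
motivic cohomology}, Clay Math. Monogr. \textbf{2}, Amer. Math. Soc., 2006.

\bibitem{Mildenhall} S. Mildenhall, \emph{Cycles in a product of elliptic
curves, and a group analogous to the class group}, Duke Math. J. \textbf{67}
(1992), 387--406.

\bibitem{Mumford} D. Mumford, \emph{Rational equivalence of 0-cycles on
surfaces}, J. Math. Kyoto Univ. \textbf{9} (1969), 195--204.

\bibitem{Roitman} A. A. Roitman, \emph{Rational equivalence of
zero-dimensional cycles}, Mat. Sb. \textbf{89} (1972), 569--585.

\bibitem{Rost} M. Rost, \emph{Chow groups with coefficients}, Doc. Math.
\textbf{1} (1996), 319--393.

\bibitem{SK} T. Shioda, T. Katsura, \emph{On Fermat varieties}, T\^ohoku
Math. J. \textbf{31} (1979), 97--115.

\bibitem{Tate} J. Tate, \emph{Algebraic cycles and poles of zeta functions},
in: Arithmetical algebraic geometry, Harper and Row, 1965, 93--110.

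\bibitem{Temkin} M. Temkin, \emph{Stable modification of relative curves},
J. Algebraic Geom. \textbf{19} (2010), 603--677.

\bibitem{TZ} Z. Tian, H. R. Zong, \emph{One-cycles on rationally connected
varieties}, Compos. Math. \textbf{150} (2014), 396--408.

\end{thebibliography}

\end{document}
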